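\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ll}{\mathcal{L}}
\DeclareMathOperator{\spt}{spt}

\title[Contact line regularity and uniqueness for the thin-film equation]{On Regularity of the Contact Line and Uniqueness for Weak Solutions of the Thin-Film Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study weak solutions with zero contact angle of $h_t+(h^mh_{xxx})_x=0$ on the real line. Let $m_*<m<3$, where $m_*=\frac12(11-\sqrt{46})\approx 2.109$. For arbitrary compactly supported data of finite energy, we prove that the contact point of every weak solution moves absolutely continuously. After the waiting time, it is $C^\infty$ and carries the travelling wave profile outside a closed set of times of Hausdorff dimension less than one. For $2\le m<3$, which includes Navier slip, we prove that a non-degenerate droplet evolves uniquely among all weak solutions for as long as it stays non-degenerate. Neither result has a smallness hypothesis. The proofs rest on two entropy inequalities whose weights are powers of the mass between a point and the contact line. One shows that flat fronts are smooth. The other is scale invariant and forces a moving front to be flat somewhere.
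\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model}
The height $h(t,x)\ge0$ of a viscous film that spreads by surface tension is modelled by
\begin{equation}\label{tfe}\tag{tfe}
h_t+(h^mh_{xxx})_x=0\qquad\text{on }(0,\infty)\times\R .
\end{equation}
Throughout, $2\le m<3$. The value $m=2$ comes from the Navier slip condition, and larger values describe weaker slippage. We work with the usual class of solutions for complete wetting. Integrals containing derivatives of $h$ are taken over $\{h>0\}$.

\begin{defin}\label{weak}
Let $0\le h_0\in H^1(\R)$ be compactly supported and not identically zero. A \emph{weak solution} is a continuous function $h\ge0$ on $[0,\infty)\times\R$, smooth on $\{h>0,\,t>0\}$, such that $h(0)=h_0$ and $h_t+j_x=0$ in distributions, where $j=1_{\{h>0\}}h^mh_{xxx}$. For every $T>0$ we require that $h\in L^\infty(0,T;H^1)$, that $h$ has bounded support in $[0,T]\times\R$, and that, with $N=|h_x|+|hh_{xx}|^{1/2}$,
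\begin{equation}\label{class}
\int_0^T\!\!\int h^mh_{xxx}^2+h^{m-4}N^6+h^{q+m-4}N^4\,dx\,dt<\infty\qquad\text{for all }q\in(0,3-m).
\end{equation}
\end{defin}

The three terms are the dissipation of energy, the Bernis integrals and the dissipation of entropy. Such solutions are also called strong, entropy or energy-dissipating solutions, see \cite[Definition 2.5]{DF}. They exist for every $h_0$ \cite{BBD,B,BP}. The class is preserved by restarting at a later time, by translations and reflections in $x$, and by $h\mapsto Ah(A^mB^4t,Bx)$. We write
\[
\zeta(t)=\inf\spt h(t),\qquad M(t,x)=\int_{-\infty}^xh(t,x')\,dx'
\]
for the left contact point and the mass function. The model for a moving front is the travelling wave
\[
h_*(t,x)=\bigl(m(x+Vt)\bigr)_+^{3/m},\qquad V=3(3-m)(2m-3).
\]

\subsection{The background}
Weak solutions go back to Bernis and Friedman \cite{BF}. Their contact points have finite speed of propagation and are H\"older continuous \cite{B,HS}, and there are sharp criteria for waiting times \cite{F,DF}. Beretta, Bertsch and Dal Passo \cite{BBD} asked whether the zero contact angle condition makes them unique.

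A second theory constructs regular solutions by perturbation. For $m=1$ it was begun by Giacomelli, Kn\"upfer and Otto \cite{GKO}. Our starting point is the theorem of John \cite{J}: in any dimension, if $\sqrt{h_0}$ is Lipschitz close to $(x_n)_+$, there is a solution with analytic free boundary, and it is unique in a small ball of a scale invariant space. Seis \cite{S} treated the source-type solution. Perturbations of $h_*$ were studied for $m=2$ by Giacomelli, Gnann, Kn\"upfer and Otto \cite{GGKO}, see also \cite{G,GP}, and for other mobilities by Gnann and Wisse \cite{GW}. These works give finer expansions than ours, but only for the solutions they construct.

Two questions lie between these theories. The first is whether the free boundary of a general weak solution is regular. For the one-dimensional porous medium equation it is smooth after the waiting time \cite{AV}, but the proof uses the comparison principle, which \eqref{tfe} lacks. Gnann and Petrache \cite{GP} regard this question as out of reach of the weak theory. The second is whether a weak solution can branch off from a regular one. Majdoub, Masmoudi and Tayachi \cite{MMT} proved uniqueness for $m=1$ and a Dirac mass as datum. Recently Taranets and Chugunova \cite{TC} proved uniqueness for all $m$ in a class where both solutions are assumed to have monotone contact zones, with $hh_{xx}/h_x^2$ in prescribed bands.

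\subsection{Outline}
We address both questions using nothing about the solution beyond Definition \ref{weak}.

In section \ref{transformation} we take $M$ as the independent variable. Unlike the von Mises transformation of \cite{J,GGKO}, this makes sense for every weak solution. Mass coordinates have been used in the perturbative theory, for instance in \cite{GI}.

Section \ref{entropies} contains the main new ingredient: the entropy $\int h^{3-m}$ of \cite{BBD,BP} is still dissipated after weighting with suitable negative powers of $M$. Singular weights in $x$ were introduced by Fischer \cite{F}, and can be used until the support reaches the singularity. Our weights travel with the contact point. The integrations by parts are organized in the manner of J\"ungel and Matthes \cite{JM}.

In section \ref{main} we combine these estimates with an excess decay argument of De Giorgi type, the waiting time bound of De Nitti and Fischer \cite{DF}, and the mean porosity argument of Koskela and Rohde \cite{KR}.

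\begin{defin}
A time $t_0>0$ is \emph{regular} if, in a neighbourhood of $t_0$, we have $\zeta\in C^\infty$, $\dot\zeta<0$ and, for some $\alpha>0$ and uniformly in $t$,
\[
h(t,x)^m=\frac{m^3|\dot\zeta(t)|}{V}\,(x-\zeta(t))^3\,\bigl(1+O((x-\zeta(t))^\alpha)\bigr)\qquad\text{as }x\downarrow\zeta(t).
\]
A profile $g$ is a \emph{non-degenerate droplet} if $\{g>0\}$ is a bounded interval, $g^{m/3}$ is $C^1$ on its closure, and the derivative of $g^{m/3}$ is nonzero at both endpoints.
\end{defin}

\begin{thm}\label{partial}
Let $m_*=\frac12(11-\sqrt{46})<m<3$. There is $\delta=\delta(m)>0$ such that every weak solution has the following properties.
\begin{enumerate}
\item[i)] $\zeta$ is nonincreasing and belongs to $W^{1,6/(m+3)}(0,T)$ for all $T$.
\item[ii)] There is $t_*<\infty$ such that $\zeta$ is constant on $[0,t_*]$ and strictly decreasing afterwards.
\item[iii)] All times $t>t_*$ are regular, except for a relatively closed set of Hausdorff dimension at most $1-\delta$.
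\end{enumerate}
\end{thm}

\begin{thm}\label{unique}
Let $2\le m<3$, and let $h$ be a weak solution whose initial value is a non-degenerate droplet. Then all small $t>0$ are regular, and
\[
T=\sup\{s\mid h(t)\text{ is a non-degenerate droplet for all }t\le s\}
\]
is positive. Every weak solution with the same initial value coincides with $h$ on $[0,T)$.
\end{thm}

Both proofs use the following criterion. It is a counterpart of the theorem of Kienzler, Koch and V\'azquez \cite{KKV} for the porous medium equation. Let $M_*$ be the mass function of $h_*$.

\begin{thm}\label{flat}
Let $2\le m<3$. There is $\eps>0$ with the following property. If a weak solution satisfies $\zeta(0)\ge-V/4$, and $|M-M_*|\le\eps$ on $\{0\le t\le1,\ x+Vt\le1\}$, then all $t\in[\frac12,\frac34]$ are regular.
\end{thm}

The results are one-dimensional. We do not prove Theorem \ref{partial} for $2\le m\le m_*$, where the discriminant \eqref{disc} is no longer positive. We also leave open whether the exceptional set is empty, and whether uniqueness persists beyond $T$.

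The proofs for sections \ref{transformation} and \ref{entropies} are collected in section \ref{proofs}. All constants may depend on $m$.

\section{Transformation to mass coordinates}\label{transformation}

\subsection{Preliminaries}
We first record versions of the local energy estimates of \cite{B,HS,DF}.

\begin{lemma}\label{local}
Let $J$ be an interval, possibly unbounded, and $J'$ its $1$-neighbourhood. Put $s=t_2-t_1$ and $\mu=\sup_{[t_1,t_2]}\int_{J'}h$. Then
\[
\sup_{[t_1,t_2]}\int_Jh_x^2+\int_{t_1}^{t_2}\!\!\int_J\bigl(h^mh_{xxx}^2+h^{m+2}\bigr)\le CK,\qquad K=\int_{J'}h_x(t_1)^2+s\mu^{m+2}.
\]
If $J$ is bounded, the same quantities on $[t_1+\delta,t_2]$ are bounded by $C(\delta,s,\mu,|J|)$.
\end{lemma}

\begin{cor}\label{basic}
\begin{enumerate}
\item[i)] Weak solutions for which $\mu$ is uniformly bounded are uniformly H\"older continuous on compact subsets of $(t_1,t_2]\times J$. If $K$ is also uniformly bounded, this holds up to $t_1$. If weak solutions converge locally uniformly on an open set to a positive function, they converge there in $C^\infty_{loc}$.
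\item[ii)] For $J=(-\infty,x+1)$ and $t\in[t_1,t_2]$,
\[
M(t,x)\le M(t_1,x+1)+Cs^{\frac1{m+2}}K^{\frac{m+1}{m+2}}.
\]
\item[iii)] There is $c_0>0$ such that, if $\zeta(t_1)\ge x$ and $s\sup_{[t_1,t_2]}M(\cdot,x)^m\le c_0\ell^{m+4}$, then $\zeta\ge x-\ell$ on $[t_1,t_2]$.
\end{enumerate}
\end{cor}

\subsection{The new variables}
Put
\[
a=3-m\in(0,1],\qquad \gamma=9-6a,\qquad\text{so that}\quad V=a\gamma .
\]
Between the two ends of the support, define $r,y,\rho,Y$ by
\[
M=\frac{e^{(m+3)r}}{m+3},\qquad y=\frac{e^{mr}}m,\qquad h=e^{3r}\rho,\qquad Y=\rho^2 .
\]
Then $dy=\rho\,dx$. Let $X(t,\cdot)$ be the right-continuous inverse of $x\mapsto y$, so that $X(t,0)=\zeta(t)$. The travelling wave becomes $\rho=1$ and $X=X_*:=y-Vt$.

Since $h(t)$ is constant on each level set of $M(t)$, the function $\rho$ is continuous in $(t,y)$ for $y>0$. For each $t$ it is positive for almost every $y$, and for $t>0$ it is smooth where it is positive. A prime or $D$ denotes $\partial_r$. Integrals in $r$ are taken over $\{\rho>0\}$, whereas integrals in $x$ of functions of $r$ and $\rho$ include the dry intervals. Weights in $r$ always vanish near the value corresponding to the total mass.

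From $\partial_x=\rho e^{-mr}D$ one finds
\begin{equation}\label{derivs}
h_x=e^{ar}\bigl(\tfrac12Y'+3Y\bigr),\qquad hh_{xx}=e^{2ar}\,Y(D+a)\bigl(\tfrac12Y'+3Y\bigr).
\end{equation}
Hence $2hh_{xx}-h_x^2=e^{2ar}S$, where
\[
S=YY''-\tfrac14Y'^2+(3+a)YY'-\gamma Y^2 .
\]
The $x$-derivative of $2hh_{xx}-h_x^2$ is $2hh_{xxx}$, and $M$ is transported with velocity $v=h^{m-1}h_{xxx}$. So on $\{\rho>0\}$ equation \eqref{tfe} reads
\begin{equation}\label{lag}
X_t=v=\tfrac12\rho^{m-1}(D+2a)S,\qquad e^{mr}(1/\rho)_t=v' .
\end{equation}
For $R,b>0$, the \emph{$(R,b)$-rescaling} at $t_0$ is the weak solution given by
\[
\tilde X(t,y)=\tfrac bR\,X(t_0+Rb^{-m-4}t,Ry),\qquad \tilde\rho(t,y)=\tfrac1b\,\rho(t_0+Rb^{-m-4}t,Ry).
\]

Let $\theta_0(\rho)=\rho\int_1^{1/\rho}z^{-a}dz$. This is $(\rho^a-\rho)/(1-a)$ for $a<1$ and $-\rho\log\rho$ for $a=1$.

\begin{lemma}\label{balance}
Put $\mathcal Q=YY''^2+Y'^4/Y+Y^3$. For every weak solution, $\int_0^T\!\int e^{2ar}\mathcal Q\,dr\,dt<\infty$. Let $\theta$ be a linear combination of $1,\rho,\theta_0$, let $f=\theta-\rho\,\partial_\rho\theta$, and let $\varphi(r)$ be smooth with all derivatives $O(e^{2ar})$. Then $\int\varphi\,\theta(\rho)\,dx$ is absolutely continuous in $t$, and
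\begin{equation}\label{bal}
\frac d{dt}\int\varphi\,\theta(\rho)\,dx=\frac12\int S\,(D-2a)\bigl[\rho^{m-1}(\varphi f)'\bigr]\,dr .
\end{equation}
\end{lemma}

\begin{lemma}\label{velocity}
Let $J$ be a bounded open $r$-interval and $\chi\in C_c^\infty(J)$. Put $\mathcal N=\int_J(YY''^2+YY'^2)\,dr$ and $\mathcal Y=\int_JY^3dr$. Then $\int\chi X\,dr$ is absolutely continuous in $t$, and
\[
\Bigl|\frac d{dt}\int\chi X\,dr+V\int\chi\rho^{m+3}dr\Bigr|\le C\,\mathcal N^{1/2}(\mathcal N+\mathcal Y)^{m/6}.
\]
The constant depends on $(\chi,J)$ only up to translation.
\end{lemma}

\subsection{Perturbations of the travelling wave}
With $z=1/\rho$, the second equation in \eqref{lag} becomes
\begin{equation}\label{zeq}
e^{mr}z_t=A''+B',\qquad A=\tfrac12\rho^{m-1}S,\quad B=\bigl(a\rho^{m-1}-\tfrac12(\rho^{m-1})'\bigr)S .
\end{equation}
Give first derivatives weight $1$ and second derivatives weight $2$. Then $A$ and $B$ are polynomials in $z',z''$ of weight at most $2$ and $3$, with coefficients that are smooth in $z>0$. Moreover $\partial A/\partial z''<0$. The linearization at $z=1$ is $\Ll u=0$, where
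\[
\Ll=e^{mr}\partial_t+DP(D),\qquad P(D)=(D+m+3)\bigl(D^2+(4a-3)D-a\gamma\bigr).
\]
As in \cite{GGKO,GW}, this operator is coercive for a suitable weight. Let $\V=e^{-ar}H^2(\R)$, $\V'=e^{-ar}H^{-2}(\R)$ and $\Hh=L^2(e^{(2a+m)r}dr)$.

\begin{lemma}\label{linear}
\begin{enumerate}
\item[i)] $\operatorname{Re}\int e^{2ar}\bar w\,DP(D)w\,dr\ge c\|w\|_\V^2$ for $w\in\V$.
\item[ii)] $\Ll$ is injective on $L^2(\R;\V\cap\Hh)$, and its inverse is bounded from $H^s(\R;\V')$ to $H^s(\R;\V)$ for every $s\ge0$. If $g\in H^s(\R;\Hh)$ vanishes for $y\ge1$, then $\Ll^{-1}(e^{mr}g)\in H^{s+1/2}(\R;\V)$.
\item[iii)] There is $\alpha\in(0,\frac12)$ with the following property. If $\Ll u=0$ for $|t|<1$, $0<y<1$, and $\iint e^{2ar}(u^2+u'^2+u''^2)\,dr\,dt\le1$ on this set, then for some number $|u_0|\le C$,
\[
|u-u_0|+|u'|+|u''|\le C(|t|+y)^{2\alpha}\qquad\text{for }|t|,y\le\tfrac12 .
\]
\end{enumerate}
\end{lemma}

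\begin{lemma}\label{smooth}
Suppose that $\rho,\rho',\rho''$ extend H\"older continuously to $[t_1,t_2]\times[0,y_0]$, with $\rho>0$, and with $\rho'=\rho''=0$ at $y=0$. Then all $t\in(t_1,t_2)$ are regular.
\end{lemma}

\section{Entropy estimates}\label{entropies}

\subsection{The relative entropy}
Let
\[
\Theta(\rho)=1-\rho-\theta_0(\rho)=\rho\int_1^{1/\rho}(1-z^{-a})\,dz .
\]
This function is convex, equals $1$ at $\rho=0$, and has a non-degenerate minimum $0$ at $\rho=1$. Define
\[
\E_R(t)=\int_{0<y<R}e^{2ar}\Theta(\rho)\,dx,\qquad
\D_R(t)=\int_{y<R}e^{2ar}\bigl(YY''^2+YY'^2+(\rho^3-1)^2\bigr)dr .
\]
We have $\Theta\le C(\rho^3-1)^2$ and $(\rho^3)'=\frac32Y^{1/2}Y'$. The Sobolev inequality for $e^{ar}(\rho^3-1)$ therefore gives $e^{2ar}\Theta\le C\D_R$ for $y<R$, and so
\begin{equation}\label{ED}
\E_R(t)\le C\bigl(X(t,R)-\zeta(t)\bigr)\D_R(t).
\end{equation}

In the next inequality nothing is assumed in the region $y<R$. There the solution may have thin necks or infinitely many components.

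\begin{prop}\label{cacc}
Let $2\le m<3$, and suppose that $|\rho-1|\le\frac12$ for $t\in[t_1,t_2]$ and $y\in[R,2R]$. Then, for every $\delta>0$,
\[
\sup_{[t_1,t_2]}\E_R+\int_{t_1}^{t_2}\D_R\,dt\le C\E_{2R}(t_1)+\int_{t_1}^{t_2}\Bigl(\delta(\D_{2R}-\D_R)+\frac{C_\delta}R\E_{2R}\Bigr)dt .
\]
\end{prop}

\begin{rem}\label{toX}
If $\sup_{[t_1,t_2]}\E_R+\int_{t_1}^{t_2}\D_R\to0$ along a sequence of solutions, then after translations in $x$ we have $X\to X_*$ locally uniformly on $[t_1,t_2]\times(0,R)$. Indeed, the bound $|1-\rho|\le\delta\rho+C_\delta\Theta$ controls $dx-dy$, and Lemma \ref{velocity} controls the velocity of an average of $X$.
\end{rem}

\subsection{A scale invariant estimate}
The second inequality holds for all weak solutions, and its left side contains no weight.

\begin{prop}\label{invariant}
Let $m_*<m<3$. For $t_1<t_2$ and $r_1\le r_0-2$,
\[
\int_{t_1}^{t_2}\!\!\int_{-\infty}^{r_0-1}(YY''^2+YY'^2)\,dr\,dt+\int_{t_1}^{t_2}\!\!\int_{r_1-1}^{r_1+1}Y^3\,dr\,dt\le C\mathcal B,
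\]
where, with $y_0=e^{mr_0}/m$,
\[
\mathcal B=y_0^a\bigl(X(t_2,y_0)-\zeta(t_2)\bigr)^{1-a}+\int_{t_1}^{t_2}\!\!\int_{r_0-2}^{r_0}Y^3\,dr\,dt .
\]
\end{prop}

\begin{cor}\label{ac}
Let $m_*<m<3$ and $p=6/(m+3)>1$. Then $\zeta$ is absolutely continuous and nonincreasing, and $\int_{t_1}^{t_2}|\dot\zeta|^p\,dt\le C\mathcal B$.
\end{cor}

\begin{proof}
Take $0\le\chi\in C_c^\infty(-1,1)$ with integral one. As $r_1\to-\infty$, we have $\int\chi(r-r_1)X\,dr\to\zeta(t)$ for every $t$. By Lemma \ref{velocity} and Proposition \ref{invariant}, the time derivatives are bounded in $L^p$ by $C\mathcal B^{1/p}$. Their positive parts tend to zero, because $\int\mathcal N\,dt\to0$.
\end{proof}

\section{Main results}\label{main}

\subsection{Flat solutions}
Here $2\le m<3$. We consider sequences of weak solutions such that, for some $T,R,L>0$,
\begin{equation}\label{seq}
X_k\to X_*\ \text{ locally uniformly on }[0,T]\times(0,R),\qquad \zeta_k(0)\ge-L .
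\end{equation}
Such solutions may have a precursor of small mass and length up to $L$. The wave overtakes it by time $L/V$.

\begin{lemma}\label{compact}
Assume \eqref{seq}. Then $\rho_k\to1$ in $C^\infty_{loc}((0,T)\times(0,R))$. Uniformly for $t\in[L/V,T]$, we have $\zeta_k(t)\to-Vt$ and $\E_{R'}(t)\to0$ for each $R'<R$.
\end{lemma}

\begin{proof}
By monotonicity, $M_k\to M_*$ uniformly on $\{x+Vt\le R'\}$. Corollary \ref{basic} i) gives the first assertion.

Let $t\ge L/V$. Then $\zeta_k(0)\ge-Vt$ and $\sup_{[0,t]}M_k(\cdot,-Vt)\to0$. Corollary \ref{basic} iii) gives $\zeta_k(t)\ge-Vt-o(1)$. The opposite bound follows from $\zeta_k\le X_k(\cdot,y)$.

Near the contact point Lemma \ref{local} yields $h_k^{3/2}\le CM_k^{1/2}$, hence $\rho_k\le Cy^{-2/3}$. Since $\Theta\le C(1+\rho^2)$, we obtain $\E_\eta\le C(X_k(t,\eta)-\zeta_k(t))+C\eta^{1/3}$. Finally $\E_{R'}-\E_\eta\to0$ for every $\eta>0$.
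\end{proof}

We call a solution \emph{$\eps$-flat} if
\begin{equation}\label{epsflat}
\sup_{|t|\le1}\E_1+\int_{-1}^1\D_1\,dt\le\eps^2\qquad\text{and}\qquad X(-1,\tfrac12)-\zeta(-1)\le\tfrac12+\tfrac V4 .
\end{equation}

\begin{lemma}\label{improve}
There are $\eps_0,C>0$ and $\vartheta\in(0,\frac18)$ such that every $\eps$-flat solution with $\eps\le\eps_0$ satisfies
\[
\|\rho-1\|_{C^3([-\frac12,\frac12]\times[\frac\vartheta2,\frac12])}\le C\eps ,
\]
and its $(\vartheta,b)$-rescaling at $0$ is $\vartheta^\alpha\eps$-flat for some $b$ with $|b-1|\le C\eps$.
\end{lemma}

\begin{proof}
Take $\eps_k$-flat solutions with $\eps_k\to0$. It suffices to prove the assertions along a subsequence, with $\vartheta$ and $C$ independent of the sequence. By Remark \ref{toX}, Lemma \ref{compact} applies from time $-1$ with $L=V/2$. Thus $\rho_k\to1$ smoothly in the interior, and $\zeta_k\to-Vt$ uniformly on $[-\frac12,1]$.

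By \eqref{zeq}, the function $u_k=(z_k-1)/\eps_k$ solves a linear parabolic equation whose coefficients converge in $C^\infty_{loc}$ to those of $\Ll$. It is bounded in $L^2_{loc}$, so a subsequence converges in $C^\infty_{loc}$ to a solution of $\Ll u=0$. Interior estimates for $u$ give the first assertion. By Fatou's lemma, Lemma \ref{linear} iii) applies to $u/C$.

Put $b_k=(1+\eps_ku_0)^{-1}$ and mark the rescaled quantities by a tilde. Then
\[
\eps_k^{-1}(\tilde z_k-1)\to u(\vartheta t,\vartheta y)-u_0
\]
smoothly on compact subsets of $[-2,1]\times(0,2]$. The limit and its first two $r$-derivatives are $O(\vartheta^{2\alpha})$. Average Proposition \ref{cacc}, with $R=\delta=1$, over $t_1\in[-2,-1]$. For any $\eta\in(0,1)$ this gives
\[
\sup_{|t|\le1}\tilde\E_1+\int_{-1}^1\tilde\D_1\le C\int_{-2}^1\bigl(\tilde\E_2-\tilde\E_\eta+\tilde\D_2-\tilde\D_1\bigr)+C\int_{-2}^1\tilde\E_\eta .
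\]
The first term on the right is at most $(C\vartheta^{4\alpha}+o(1))\eps_k^2$, with $C$ independent of $\eta$ and $\vartheta$. For the second we use \eqref{ED}. Since $\tilde X_k(t,\eta)-\tilde\zeta_k(t)\to\eta$ uniformly and $\int_{-2}^1\tilde\D_1\le C(\vartheta)\eps_k^2$, it is at most $C(\vartheta)(\eta+o(1))\eps_k^2$.

Choosing first $\vartheta$ and then $\eta$ small, we obtain the first condition in \eqref{epsflat} with $\vartheta^\alpha\eps_k$. The second holds because $\tilde X_k(-1,\frac12)-\tilde\zeta_k(-1)\to\frac12$.
\end{proof}

\begin{prop}\label{regular}
Assume \eqref{seq}, and let $L/V<t_1<t_2<T$ and $R'<R$. For large $k$, all $t\in[t_1,t_2]$ are regular. Moreover, $\rho_k-1$ and its first three $r$-derivatives tend to zero uniformly on $[t_1,t_2]\times(0,R']$.
\end{prop}

\begin{proof}
Enlarge $[t_1,t_2]$ slightly and fix a small $R_0$. By Lemma \ref{compact} and Proposition \ref{cacc}, the $(R_0,1)$-rescalings at all $t_0\in[t_1,t_2]$ are $\eps_k$-flat, with $\eps_k\to0$. Iterate Lemma \ref{improve}. The products of the factors $b$ converge geometrically to some $b(t_0)=1+O(\eps_k)$. For $2|t-t_0|\le y\le R_0/2$ we obtain
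\[
|\rho_k-b(t_0)|+\sum_{i=1}^3|D^i\rho_k|+y\sum_{i=0}^2|\partial_tD^i\rho_k|\le C\eps_ky^\alpha .
\]
Comparing two values of $t_0$ shows that $b(\cdot)\in C^\alpha$. Hence $\rho_k,\rho_k',\rho_k''$ are $C^\alpha$ up to $y=0$, and Lemma \ref{smooth} applies. For $y\ge R_0/2$ the convergence follows from Lemma \ref{compact}.
\end{proof}

Theorem \ref{flat} follows, since a sequence of counterexamples with $\eps\to0$ would satisfy \eqref{seq} with $T=R=1$ and $L=V/4$.

\subsection{Proof of Theorem \ref{partial}}
Now $m_*<m<3$. Part i) is Corollary \ref{ac}. For an interval $I=[t,t']$ let $\omega(I)=\zeta(t)-\zeta(t')$.

We use the following theorem of De Nitti and Fischer \cite[Theorem 2.3]{DF}. For $2<m<3$, a point $x_0\notin\spt h_0$ is reached by the support no later than at time
\[
C\Bigl(\sup_{R>0}R^{-1-4/m}\int_{x_0-R}^{x_0+R}h_0\Bigr)^{-m}.
\]
Restarting at time $t$ and letting $x_0\uparrow\zeta(T)$, we obtain
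\begin{equation}\label{harnack}
M(t,\zeta(T)+R)\le C(T-t)^{-1/m}R^{1+4/m}\qquad(0\le t<T,\ R>0).
\end{equation}
In particular, $\zeta$ is not constant.

Apply \eqref{harnack} with $R=\omega([T-(1+c)s,T])$. For small $c$, Corollary \ref{basic} iii) on $[T-(1+c)s,T-s]$ shows that $\omega([T-s,T])\ge R/2$. By iteration there is $\kappa=\kappa(m)>0$ such that
\begin{equation}\label{doubling}
\omega([T-s,T])\ge\tfrac12(s/s')^\kappa\,\omega([T-s',T])\qquad(0<s\le s'\le T).
\end{equation}
This proves ii). The main step towards iii) is the next lemma, in which $3I$ is the interval concentric with $I$ and three times as long.

\begin{lemma}\label{hole}
For every $K\ge1$ there is $\ell>0$ with the following property. If $3I\subset(0,\infty)$ and $0<\omega(3I)\le K\omega(I)$, then $3I$ contains an interval of length $\ell|I|$ consisting of regular times.
\end{lemma}

\begin{proof}
By scaling and translation, let $I=[-1,1]$, $\omega(I)=1$ and $\zeta(3)=0$. Constants may depend on $K$.

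\emph{Step 1: uniform bounds.} By \eqref{harnack} and Corollary \ref{basic} i), $h$ has a uniform H\"older bound on $[-2,2]\times(-\infty,K]$. Choose $t_1\in I$ with $\omega([t_1,1])=\frac12$. By Corollary \ref{basic} iii), there is $t_2\in[t_1,1]$ with $M(t_2,K)\ge M(t_2,\zeta(t_1))\ge c$. Thus $M(\cdot,K)\ge c/2$ on $J=[t_2,t_2+\delta]$, where $\delta=\delta(K)$.

Consequently $\mathcal B\le C$ on $J$ for a fixed $r_0$, and $\|\dot\zeta\|_{L^p(J)}\le C$. Since $\omega([-1,t_2])\ge\frac12$, inequality \eqref{doubling} gives $\omega(J')\ge c$ for the middle third $J'$ of $J$.

\emph{Step 2: choice of a scale and a time.} Suppose that the lemma fails for solutions $h_k$ and lengths $\ell_k\to0$. Choose integers $L_k\to\infty$ so slowly that $e^{-2mL_k^2}/\ell_k\to\infty$. By Proposition \ref{invariant}, some $r_k\in\{-2iL_k\mid1\le i\le L_k\}$ satisfies
\[
\int_J\int_{|r-r_k|<L_k}(YY''^2+YY'^2)\,dr\,dt\le\frac C{L_k},\qquad\int_J\int_{|r-r_k|<1}Y^3\,dr\,dt\le C .
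\]
Put $R_k=e^{mr_k}$. Then $R_k\to0$ and $R_k/\ell_k\to\infty$.

The functions $\omega([t-R_k,t])/R_k$ are bounded in $L^p(J')$, and their integrals are bounded below. So they exceed some $c>0$ on a set of measure at least $c$. By the weak type maximal inequality, this set contains a time at which the maximal functions of the two inner integrals above are at most $C'/L_k$ and $C'$.

Pass to the $(R_k,1)$-rescaling at this time. Then
\begin{equation}\label{limit}
Y_kY_k''^2+Y_kY_k'^2\to0\ \text{ in }L^1_{loc}(\R^2),\qquad Y_k^3\text{ is bounded in }L^1_{loc}(\R^2).
\end{equation}
The second bound extends from $|r|<1$ by the Poincar\'e inequality for $\rho_k^3$. Also $\zeta_k(-1)\ge\zeta_k(0)+c$. By Corollary \ref{basic} iii), $M_k(t,\zeta_k(0)+c)\ge c'$ for some $t\in[-1,0]$. After a bounded shift in $t$ and a translation in $x$ we therefore have, with a fixed $y_1>0$,
\[
\zeta_k(0)=0,\qquad X_k(0,y_1)\le c .
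\]

\emph{Step 3: the limit is a travelling wave.} We pass to subsequences freely. By Helly's theorem, $X_k(0,\cdot)\to X_0$ on $(0,y_1)$, with $0\le X_0\le c$. Let $\chi\in C_c^\infty(\{y<y_1\})$ with $\int\chi\,dr=1$. By Lemma \ref{velocity} and \eqref{limit}, $\frac d{dt}\int\chi X_k\,dr$ is bounded in $L^p_{loc}$. Changing $\chi$ changes it by $o(1)$ in $L^1_{loc}$. Hence
\[
\int\chi X_k(t)\,dr\to\int\chi X_0\,dr+g(t)
\]
locally uniformly in $t$, with $g$ independent of $\chi$.

For almost every $t$, we have $(\rho_k^3)'(t)\to0$ in $L^2_{loc}$. So every subsequence of $\rho_k(t)$ has a further subsequence converging locally uniformly to a constant $b\in[0,\infty]$. The value $b=0$ is impossible, because $dX_k\ge dy/\rho_k$ and $X_0$ is finite. For $b>0$ we get $\partial_yX_0=1/b$. Thus $b$ depends neither on $t$ nor on the subsequence, and it is finite by Fatou's lemma.

Since $m+3<6$, it follows that $\rho_k^{m+3}\to b^{m+3}$ in $L^1_{loc}$, and so $g(t)=-Vb^{m+3}t$. By monotonicity in $y$,
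\[
X_k\to X_0(0+)+y/b-Vb^{m+3}t\qquad\text{locally uniformly on }\R\times(0,y_1).
\]
After a fixed rescaling and translation, \eqref{seq} holds for some $L$ and every $T$. By Proposition \ref{regular}, the interval $J$ contains regular intervals of length comparable to $R_k$ in the original variables. This contradicts $R_k/\ell_k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{partial} iii)]
The set of regular times is open by definition. Let $E$ be its complement in a compact subinterval of $(t_*,\infty)$. We follow \cite{KR}.

For $t\in E$ let $I_k=[t-3^{-k},t+3^{-k}]$. By \eqref{doubling}, $c\,3^{-\kappa k}\le\omega(I_k)\le C$ for $k\ge k_0$, uniformly in $t$. Put $K=3^{3\kappa}$. Then $\omega(I_{k-1})>K\omega(I_k)$ for at most $n/3+C$ indices $k\le n$. Hence, for large $n$, Lemma \ref{hole} applies to $I_k$ for at least $n/2$ indices $k\le n$, with $\ell=\ell(m)$.

Consider the Whitney intervals $W$ of $\R\setminus E$ of length at most one. For each such index, the midpoint of the regular interval lies in some $W$ with $|W|\sim3^{-k}$ and $I_k\subset\Lambda W$, where $\Lambda=\Lambda(m)$. So $F=\sum_W1_{\Lambda W}$ is at least $c(m)n$ on the $3^{-n}$-neighbourhood of $E$.

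On the other hand, $\int Fg\le C\Lambda\int_{\bigcup W}g^*$ for $g\ge0$, where $g^*$ is the maximal function. By duality, $\|F\|_{L^q}\le C\Lambda q\,|\bigcup W|^{1/q}$ for all $q\ge1$. Thus $e^{c(m)F}$ is locally integrable. The $3^{-n}$-neighbourhood of $E$ therefore has measure at most $C3^{-\delta n}$ with $\delta=\delta(m)>0$, and $\dim E\le1-\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{unique}}
Again $2\le m<3$. Normalize so that $\zeta(0)=0$ and $\rho(0,0+)=1$. Then
\[
M(0,R)\le C_0R^{1+3/m},\qquad\int_0^Rh_x(0)^2\le C_0R^{6/m-1}\qquad(R>0),
\]
and these bounds are invariant under $(R,1)$-rescalings. Steps 1--3 apply to every weak solution with this initial value.

\emph{Step 1: the region $y\gg t$.} There are $A_0,K$ such that $M(t,R)\le A_0R^{1+3/m}$ whenever $R\ge Kt$. For large $R$ this follows from conservation of mass. Suppose it holds at $3R$, and rescale to $R=1$. Corollary \ref{basic} ii) gives
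\[
M(t,1)\le2^{1+3/m}C_0+C(A_0,C_0)K^{-1/(m+2)}\qquad\text{for }t\le1/K .
\]
So it holds at $R$ if $A_0=2^{2+3/m}C_0$ and $K$ is large.

By Lemma \ref{local} and Corollary \ref{basic} i), the $(R,1)$-rescalings of $h$ and $M$ are equicontinuous on compact subsets of $[0,1/K]\times\R$. Hence
\begin{equation}\label{outer}
\rho(t,y)-\rho(0,y)\to0\qquad\text{as }t/y\to0,
\end{equation}
uniformly away from the right end of the droplet.

\emph{Step 2: the region $y\lesssim t$.} For small $s$ put
\[
\Phi(R)=R^{-1-2a/m}\Bigl(\sup_{[0,s]}\E_R+\int_0^s\D_R\,dt\Bigr).
\]
By \eqref{outer}, Proposition \ref{cacc} applies for $Ks\le R\le y_1$ if $K$ is large and $y_1$ is small. Choosing $\delta$ small and then $K$ large, we get
\[
\Phi(R)\le\tfrac12\Phi(2R)+CR^{-1-2a/m}\E_{2R}(0).
\]
The last term tends to zero with $R$, and $\Phi$ is bounded on $[y_1,2y_1]$ by Lemma \ref{balance}. Iteration shows that $\Phi(Ks)\to0$ as $s\to0$, for every large $K$.

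By Remark \ref{toX}, the $(s,1)$-rescalings satisfy \eqref{seq} with $T=1$, $R=K$ and any $L>0$. We apply Proposition \ref{regular} near the rescaled time $\frac12$. It shows that all small $t>0$ are regular. It also shows that $\rho-1,\rho',\rho''\to0$ as $t\to0$, uniformly for $y/t$ bounded.

\emph{Step 3: uniform bounds.} Let $\Lambda=1+(y/t)^{1/4}$. We claim that, away from the right end,
\begin{equation}\label{small}
|\rho(t,y)-\rho(0,y)|+\Lambda^{-1}|\rho'|+\Lambda^{-2}|\rho''|\le\eps(t),\qquad\eps(t)\to0\text{ as }t\to0 .
\end{equation}
By Step 2 and \eqref{outer}, it remains to bound the derivatives along sequences with $t/y\to0$. Rescale $h$ about $(0,X(t,y))$, using $t$, $t^{1/4}y^{3/4}$ and $y^{3/m}$ as units of time, length and height. By Step 1, a subsequence converges locally uniformly to a positive constant. By Corollary \ref{basic} i) it converges smoothly near time $1$, which proves \eqref{small}.

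The same statements hold at the right end. Since $(h^{m/3})_x=\rho^{m/3}(m\rho+\frac m3\rho')$, the profile $h(t)$ is a non-degenerate droplet for small $t$. Thus $T>0$.

\emph{Step 4: two solutions.} Let $u=z_1-z_2$, where both solutions have the given initial value. Fix $\eps>0$ and take $t$ so small that $\eps(t)\le\eps$ for both. Let $\chi(r)$ be a cut-off that equals one on the first two thirds of the mass and vanishes on the last quarter. With $\varphi=\chi^4e^{2ar}$, equation \eqref{zeq} gives
\[
\frac12\frac d{dt}\int\varphi e^{mr}u^2\,dr=\int(\varphi u)''(A_1-A_2)-(\varphi u)'(B_1-B_2)\,dr .
\]
There are no boundary terms, because three $r$-derivatives of $z_i$ are bounded for $t>0$.

Replace the two differences by their linearizations at $(z(0,r),0,0)$. The resulting quadratic form has continuous coefficients and a negative leading coefficient. As $r\to-\infty$, its coefficients tend to those of the form in Lemma \ref{linear} i), with the opposite sign. By G\aa rding's inequality it is at most $-c\|\chi^2u\|_\V^2+C\int_{\spt\chi}e^{(2a+m)r}u^2\,dr$.

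By \eqref{small} and the weights of $A$ and $B$, the error in this replacement is at most
\[
C\eps\int_{\spt\chi}e^{2ar}\bigl(u''^2+\Lambda^2u'^2+\Lambda^4u^2\bigr)dr\le C\eps\int_{\spt\chi}e^{2ar}\Bigl(u''^2+u^2+\frac{e^{mr}}tu^2\Bigr)dr .
\]
Here we interpolated on unit intervals in $r$.

Now add the reflected estimate for the right end. Each cut-off equals one where the other varies. On the overlap, both versions of $u$ are smooth positive multiples of $1/h_1-1/h_2$, taken at equal mass. For small $\eps$, the sum $F$ of the two functionals therefore satisfies
\[
\dot F\le C(1+\eps/t)F,
\]
with $C$ independent of $\eps$.

The functions $h_i$ and $M_i$ are H\"older continuous in $(t,x)$, and $|\partial_M(h_i^{3/2})|^2dM=\frac94(\partial_xh_i)^2dx$. So $h_i$ is H\"older continuous in $(t,M)$. This gives $|u|\le C\min(1,t^\sigma e^{-3r})$ and $F\le Ct^{\sigma'}$ for some $\sigma,\sigma'>0$. If $C\eps<\sigma'$, Gronwall's lemma yields $F=0$ for small $t$. By \eqref{lag}, the two solutions then coincide for small $t$.

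If they agree on $[0,t_1]$ with $t_1<T$, we repeat the argument from $t_1$. This proves the theorem. \qed

\section{The proofs}\label{proofs}

\begin{proof}[Proof of Lemma \ref{local}]
Let $w=h^{(m+2)/6}$. We start from the weighted energy inequality of \cite{B,HS}: for smooth $\phi(t,x)\ge0$,
\[
\int\phi^6h_x^2\,\Big|_{t_1}^{t_2}+c\iint\phi^6\bigl(h^mh_{xxx}^2+w_x^6\bigr)\le\iint(\phi^6)_th_x^2+C\iint w^6\bigl(\phi_x^6+|\phi\phi_{xx}|^3\bigr).
\]
It follows from the local energy identity and Bernis' weighted interpolation inequalities. The identity holds for all solutions of Definition \ref{weak}. Indeed, if one inserts a cut-off $\chi(h/\delta)$ vanishing near $h=0$, the additional terms are bounded by
\[
C\iint_{h\le\delta}h^m|h_{xxx}|\bigl(N^3/h^2+N^2/h\bigr),
\]
and this tends to zero by \eqref{class}.

Take $\phi=\psi^k$ with $k=m+2$, where $\psi$ is a cut-off between $J$ and $J'$. Let $W=\psi^kw$ and $q=6/k$. Then $\|W\|_q^q\le\mu$ and $\int\psi^{6k-6}w^6\le\|W\|_\infty^{6-q}\mu$. The Gagliardo--Nirenberg inequality gives $\|W\|_\infty\le C\|W_x\|_6^\sigma\|W\|_q^{1-\sigma}$ with $\sigma<1$. By Young's inequality,
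\[
\int\psi^{6k-6}w^6\le\delta\int\psi^{6k}w_x^6+C_\delta\mu^{m+2}.
\]
This proves the first assertion. For the second, let $\psi$ also vanish at $t_1$, and use $\psi^{6k-1}h_x^2\le\delta\psi^{6k}w_x^6+C_\delta h^{(4-m)/2}$, where $(4-m)/2\le1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{basic}]
Local bounds for $h$ in $L^\infty H^1$ and for $j$ in $L^2$ give a local $C^{1/8}$ bound, as in \cite{BF}. Where $h$ is bounded below, Schauder estimates apply to $M_t+h^mM_{xxxx}=0$. This proves i).

For ii), use
\[
M(t,x)\le\int_x^{x+1}M(t)\le M(t_1,x+1)+\int_{t_1}^{t_2}\!\!\int_x^{x+1}|j|
\]
together with H\"older's inequality.

In case iii), let $\mu(x')=\sup_tM(t,x')$. By ii) and scaling, $\mu(x'-\ell')\le Cs\,\ell'^{-m-4}\mu(x')^{m+1}$ for all $x'\le x$ and $\ell'>0$. Iterating with $\ell'=2^{-i}\ell$ gives $\mu(x-\ell)=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{balance}]
Hardy's inequality for $h^{(m+7)/6}$, as a function of $M$, gives
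\[
\int e^{2ar}\rho^{m+7}dr=C\int h^{m+7}M^{-6}dM\le C\int h^{m-4}h_x^6\,dx .
\]
By \eqref{derivs},
\[
e^{2ar}\mathcal Q\,dr\le Ce^{2ar}Y^3dr+C\rho^{a/3}h^{-1-a/3}N^4dx .
\]
Where $\rho\le1$, the last term is integrable by \eqref{class} with $q=2a/3$. Where $\rho\ge1$, Young's inequality bounds it by $Ch^{m-4}N^6dx+Ce^{2ar}\rho^{m+7}dr$. This proves the first assertion.

Here and below, integrations by parts on $\{Y>0\}$ are justified by inserting a factor $\chi(Y/\delta)$ that vanishes near $Y=0$. Its derivative is bounded by $C|Y'|/Y$ and supported in $\{Y\le\delta\}$. In each case the resulting integrand is bounded by a multiple of $e^{2ar}(1+\mathcal Q)$, so its integral tends to zero. For a term $G(Y)'$ we first subtract $G(0)$.

By the first assertion we may assume that $\varphi$ has compact support. For $\theta=\rho$, both sides of \eqref{bal} vanish. For $\theta=1$, the equation $M_t=-j\in L^2$ gives $\frac d{dt}\int\varphi\,dx=-\int\varphi'v\,dr$, and we integrate by parts.

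For $\theta=\theta_0$ we have $f=\rho^a$. Let $f_\delta(\rho)=\rho^a\chi(\rho^2/\delta)$ and $\eta_\delta(\rho)=\int_1^{1/\rho}f_\delta(1/z)\,dz$. Since $\eta_\delta$ is constant near $0$, the function $\eta_\delta(\rho)$ is smooth for $t>0$. By \eqref{lag},
\[
\frac d{dt}\int\varphi\rho\,\eta_\delta\,dx=\int\varphi f_\delta v'\,dr=\frac12\int S(D-2a)\bigl[\rho^{m-1}(\varphi f_\delta)'\bigr]dr .
\]
Because $m-1+a=2$, the integrand is bounded by $C|S|(Y+|Y''|+Y'^2/Y)\le C\mathcal Q$. Moreover $\rho\eta_\delta\to\theta_0$ locally uniformly on $[0,\infty)$. We conclude by dominated convergence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{velocity}]
Let $\nu=(m-1)/2\in[\frac12,1)$. As in the case $\theta=1$ above,
\[
\frac d{dt}\int\chi X\,dr=\int\chi v\,dr=-\frac12\int S(D-2a)(\chi Y^\nu)\,dr .
\]
The term $-\gamma Y^2$ in $S$ contributes $-V\int\chi\rho^{m+3}-\gamma\int\chi Y^{\nu+1}Y'$. In the term $\chi(Y^\nu)'Y'^2$ we integrate by parts once more. The error is then at most
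\[
C\int_{\spt\chi}(|Y''|+|Y'|)(Y^\nu|Y'|+Y^{\nu+1})\le C\mathcal N^{1/2}\Bigl(\int_{\spt\chi}Y^{2\nu-1}Y'^2+Y^{2\nu+1}\Bigr)^{1/2}.
\]
A further integration by parts, with a larger cut-off, gives
\[
\int_{\spt\chi}Y^{2\nu-1}Y'^2\le C\int_JY^{2\nu}(|Y''|+|Y'|)\le C\mathcal N^{1/2}\Bigl(\int_JY^{4\nu-1}\Bigr)^{1/2}.
\]
Since $4\nu-1\le3$ and $2\nu+1=m$, H\"older's inequality completes the proof.
\end{proof}

We come to the two computations on which everything else depends.

\begin{proof}[Proof of Proposition \ref{cacc}]
Put $w=Y^{-a/2}$ and $\xi=(w-1)_+$. For $\theta=\Theta$ we have $f=1-\rho^a$. With $\varphi=e^{2ar}$, the integrand on the right of \eqref{bal}, including the factor $\frac12$, is
\[
-\frac a4e^{2ar}S\,\bigl(Y''+(4-(4-2a)w)Y'\bigr).
\]
Define
\begin{align*}
\Gamma&=\gamma(4-2a)+5\xi\bigl((3-a)\xi-\tfrac32+\tfrac23a\bigr),\qquad G(Y)=\int_Y^1\bigl[Y^2(w-1)\Gamma\bigr]\,dY,\\
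F&=\tfrac1{12}Y'^3+\bigl(1-\tfrac a6-w\bigr)YY'^2+(\gamma+5\xi^2)Y^2Y'+G(Y),\\
\mathcal P&=S\,\bigl(Y''+(4-(4-2a)w)Y'\bigr)+(D+2a)F .
\end{align*}
The added term is an exact derivative after multiplication by $e^{2ar}$. Expanding with $Yw'=-\frac a2wY'$ gives the identity
\[
\mathcal P=YZ^2+5\xi^2Y^2Z+Q\,YY'^2+2aG,
\]
where
\begin{align*}
Z&=Y''+\bigl(\tfrac92+\tfrac a3-(3-a)w\bigr)Y',\\
Q&=\tfrac{39}4-9a-\tfrac49a^2+\bigl(15-7a+\tfrac43a^2\bigr)w-(3-a)^2w^2+5\xi\bigl((2-a)w-2\bigr).
\end{align*}
Recall that $0<a\le1$. For $w\le1$ we have $Q\ge\frac{11}{36}+(6-a)w$. For $w\ge1$,
\[
Q=(1+a-a^2)w^2-\bigl(5+2a-\tfrac43a^2\bigr)w+\tfrac{79}4-9a-\tfrac49a^2\ge w^2-6w+10 .
\]
Thus $Q\ge c(1+w^2)$ in both cases.

Next, $YZ^2+5\xi^2Y^2Z\ge\frac3{28}YZ^2-7Y^3\xi^4$. For $Y<1$,
\[
Y^3\xi^4=\int_Y^1\bigl[Y^2\xi^3(2aw-3\xi)\bigr]dY\le2a\int_Y^1\bigl[Y^2\xi^3\bigr]dY .
\]
Moreover $\Gamma-7\xi^2\ge6-\frac{15}2\xi+3\xi^2\ge1$. Hence, for all $Y$,
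\[
2aG-7Y^3\xi^4\ge2a\int_Y^1\bigl[Y^2(w-1)\bigr]dY\ge c(\rho^3-1)^2 .
\]
Altogether,
\begin{equation}\label{coercive}
\mathcal P\ge c\bigl(YY''^2+YY'^2+(\rho^3-1)^2\bigr).
\end{equation}

Now let $\varphi=\psi e^{2ar}$, where $\psi$ decreases from $1$ to $0$ inside $J=\{R<y<2R\}$. The length of $J$ in the variable $r$ does not depend on $R$. Then
\begin{equation}\label{withR}
-\frac4a\frac d{dt}\int\varphi\,\Theta\,dx=\int e^{2ar}(\psi\mathcal P+\mathcal R)\,dr .
\end{equation}
Here $\mathcal R$ is linear in $\psi',\psi''$. It is a polynomial of weight at most three in $Y',Y''$, with coefficients that are locally $C^{1,1}$ in $Y>0$.

For $Y-1$ smooth, small and compactly supported, the right side of \eqref{withR} equals $\frac4a\int(v+V)(\varphi f)'dr$. This vanishes to second order at $Y\equiv1$, and so does $\mathcal P$. Hence the constant and linear parts of the Taylor expansion of $\mathcal R$ integrate to zero. Since $|\rho-1|\le\frac12$ on $J$, what remains is bounded by
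\[
C\int_Je^{2ar}\bigl(|Y''|(|Y'|+|Y-1|)+|Y'|^3+Y'^2+(Y-1)^2\bigr)dr .
\]
We have $\|Y'\|_{L^4(J)}^4\le C\|Y-1\|_{L^\infty(J)}^2\|Y-1\|_{H^2(J)}^2$. Together with the usual interpolation inequality for $\|Y'\|_{L^2(J)}$, this bounds the last expression by
\[
\int_Je^{2ar}\bigl(\delta YY''^2+C_\delta(Y-1)^2\bigr)dr\le\delta(\D_{2R}-\D_R)+C_\delta R^{-1}\E_{2R}.
\]
The proposition follows from \eqref{coercive} and \eqref{withR}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{invariant}]
Here $a<1$. Formula \eqref{bal} with $\theta=\rho^a$ reads
\begin{equation}\label{Iphi}
\frac d{dt}\int\varphi\rho^adx=\frac{a(1-a)}4I[\varphi],\qquad I[\varphi]=\int S(D-2a)\bigl(\varphi Y'+\tfrac2a\varphi'Y\bigr)dr .
\end{equation}

\emph{Exponential weights.} Let $\varphi=e^{\lambda r}$ with $\lambda=2a\tau$. The integrand is $\varphi S(Y''+b_1Y'-b_0Y)$, where
\[
b_1=4\tau-2a(1-\tau),\qquad b_0=8a\tau(1-\tau).
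\]
Put
\[
F=\tfrac1{12}Y'^3+\bigl(\tfrac{b_1}4-\tfrac\lambda{12}\bigr)YY'^2+(\gamma+b_0)Y^2Y'+\tfrac13\bigl(\gamma(b_1-\lambda)+b_0(3+a-\lambda)\bigr)Y^3 .
\]
Then
\begin{equation}\label{polyid}
S(Y''+b_1Y'-b_0Y)+(D+\lambda)F=YY''^2+c_1YY'Y''+c_2YY'^2+c_3Y^3,
\end{equation}
with
\begin{align*}
c_1&=3-2a+\bigl(6+\tfrac83a\bigr)\tau,\\
c_2&=18-18a-2a^2+(12+28a+a^2)\tau-\bigl(16a-\tfrac23a^2\bigr)\tau^2,\\
c_3&=\tfrac23a\tau\bigl[\gamma(12-2a-8\tau)+8a\tau(1-\tau)(3+a-2a\tau)\bigr].
\end{align*}
For $0\le\tau\le1$ we have $c_3\ge\frac43a\gamma\tau$. The function $\Delta=c_2-c_1^2/4$ is concave in $\tau$, and
\begin{equation}\label{disc}
\Delta(0)=\tfrac{63}4-15a-3a^2,\qquad\Delta(1)=\tfrac{39}4-9a-\tfrac49a^2>0 .
\end{equation}
The condition $\Delta(0)>0$ is equivalent to $m>m_*$. So for $0\le\tau\le1$, the right side of \eqref{polyid} is at least $c(YY''^2+YY'^2+\tau Y^3)$.

\emph{Slowly varying weights.} We would like to take $\tau=0$, but Lemma \ref{balance} only allows $\tau=1$ near $r=-\infty$. We connect the two exponents slowly, as in Agmon's estimates. Identity \eqref{polyid} is polynomial in $\lambda$, so we may replace $\lambda^i$ by $\varphi^{(i)}$. For every admissible $\varphi$ this gives
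\[
I[\varphi]=\int\varphi YY''^2+\varphi_1YY'Y''+\varphi_2YY'^2+\varphi_3Y^3\,dr,\qquad\varphi_i=c_i\bigl(\tfrac D{2a}\bigr)\varphi .
\]
Let
\[
\phi(r)=\bigl(1+e^{-\eps(r-r_1)}\bigr)^{-2a/\eps},\qquad\tau(r)=\bigl(1+e^{\eps(r-r_1)}\bigr)^{-1}.
\]
Then $\phi\le\min(1,e^{2a(r-r_1)})$, $\phi'=2a\tau\phi$ and $\tau'=-\eps\tau(1-\tau)$. Hence $\phi^{(i)}/\phi=(2a\tau)^i+O(\eps\tau)$. We fix $\eps=\eps(m)$ so small that the lower bound above survives these errors.

Take $\varphi=\psi^4\phi$, where $\psi$ decreases from $1$ to $0$ on $[r_0-1,r_0]$. The polynomials $c_1,c_2,c_3$ have degrees $1,2,4$, so
\[
I[\varphi]\ge c\int\varphi(YY''^2+YY'^2+\tau Y^3)-C\int_{r_0-1}^{r_0}\bigl(\psi^3Y|Y'Y''|+\psi^2YY'^2+Y^3\bigr).
\]
Choose $\tilde\psi\le\psi$ supported in $[r_0-2,r_0]$ and equal to $\psi$ on $[r_0-1,r_0]$. On its support $\phi\ge c$, and
\[
\int\tilde\psi^2YY'^2=-\tfrac12\int\tilde\psi^2Y^2Y''+\tfrac16\int(\tilde\psi^2)''Y^3 .
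\]
By Young's inequality, the error is therefore at most $\delta\int\varphi YY''^2+C_\delta\int_{r_0-2}^{r_0}Y^3$.

Integrate \eqref{Iphi} in time. Since $dy=\rho\,dx$, H\"older's inequality gives $\int\varphi\rho^adx\le y_0^a(X(t,y_0)-\zeta(t))^{1-a}$. We obtain
\[
\int_{t_1}^{t_2}\!\!\int_{-\infty}^{r_0-1}\phi\,(YY''^2+YY'^2+\tau Y^3)\,dr\,dt\le C\mathcal B,
\]
with $C$ independent of $r_1$. On $|r-r_1|\le1$ we have $\phi\tau\ge c$, which bounds the second integral in the proposition. As $r_1\to-\infty$ we have $\phi\uparrow1$, which bounds the first.
\end{proof}

We finish with the linear theory and the smoothness in time.

\begin{proof}[Proof of Lemma \ref{linear}]
At $D=-a+i\xi$, the real part of $DP(D)$ is
\[
\bigl(\xi^2+a(6-2a)\bigr)\bigl(\xi^2+3a(2-a)\bigr)+(6-3a)(3-2a)\xi^2\ge c(1+\xi^4).
\]
Plancherel's theorem gives i).

For ii), take the Fourier transform in $t$, with frequency $\tau\ne0$, and apply the Lax--Milgram lemma on $\V\cap\Hh$. Real and imaginary parts give, for $\Ll w=F$,
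\[
\|\hat w\|_\V^2+|\tau|\,\|\hat w\|_\Hh^2\le C\Bigl|\int e^{2ar}\hat F\,\bar{\hat w}\,dr\Bigr| .
\]
So $\|\hat w\|_\V\le C\|\hat F\|_{\V'}$. For $F=e^{mr}g$ we also get $|\tau|^{1/2}\|\hat w\|_\V\le C\|\hat g\|_\Hh$.

For iii), call $\psi=\psi_1(t)\psi_2(y)$ a cut-off if $0\le\psi\le1$, $\psi_1\in C_c^\infty(-1,1)$, $\psi_2\in C_c^\infty([0,1))$, and $\psi_2=1$ near $0$. Then $\Ll(\psi u)=e^{mr}\psi_tu$, up to terms compactly supported in $\{y>0\}$, where interior estimates apply. By ii) and induction, $\psi u$ is bounded in $H^s(\R;\V)$ for all $s$. In particular $|\partial_t^ku|\le C_ke^{-ar}$ for $|t|,y\le\frac12$.

For fixed $t$, both $u$ and $u_t$ therefore solve an equation $DP(D)w=O(e^{(m-a)r})$ with $w=O(e^{-ar})$ as $r\to-\infty$. Here $m-a\ge1$. The quadratic factor of $P$ is negative at $0$ and at $-a$, where it equals $3a^2-6a$. So $DP(D)$ has two roots below $-a$, the simple root $0$, and one positive root. By variation of constants, $w=w_0(t)+O(y^{2\alpha})$ and $w',w''=O(y^{2\alpha})$ for some $\alpha>0$. Applied to $u_t$, this shows that the boundary value of $u$ is Lipschitz in $t$. Assertion iii) follows.
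\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth}]
Lemma \ref{velocity} gives $\dot\zeta=-V\rho(t,0)^{m+3}$. The expansion of $h$ follows from $h^m=(my)^3\rho^m$ and $dy=\rho\,dx$. It remains to prove that $\zeta\in C^\infty$.

Fix $t_0\in(t_1,t_2)$ and $s_0>0$, and let $\alpha<\frac12$ be a H\"older exponent in the hypothesis. Pass to the $(R,\rho(t_0,0))$-rescaling at $t_0$. For small $R$, the function $u=z-1$ and its jet $Ju=(u,u',u'')$ satisfy $|Ju|\le\eps$ for $|t|,y\le1$. By \eqref{zeq},
\[
\Ll u=\sum_{i=1}^2D^iF_i(Ju),
\]
where the $F_i$ are smooth and vanish to second order at $0$. We claim that, if $\eps\le\eps(s_0)$, then $\psi u\in H^{s_0}(\R;\V)$ for all cut-offs $\psi$ as in the preceding proof.

By hypothesis this holds with exponent $s=\alpha/2$. Suppose it holds with some $s<s_0$. Let $U=\tilde\psi Ju$, where $\tilde\psi$ is a cut-off equal to one near $\spt\psi$. For each fixed $y$, let $T$ denote Bony's paraproduct in $t$. We use three standard facts \cite[Chapter 2]{BCD}:
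\begin{itemize}
\item $\|T_g\|_{H^s\to H^s}\le C_s\|g\|_\infty$;
\item $\|F_i(U)-T_{\nabla F_i(U)}U\|_{H^{s+\alpha}}\le C\|U\|_{H^s}$, with $C$ depending on $\|U\|_{C^\alpha}$;
\item for $g\in C^\alpha$, the commutator $[\psi,T_g]$ maps $H^s$ to $H^{s+\alpha}$.
\end{itemize}
All bounds are uniform in $y$, and $u$ is smooth for $y>0$. Thus $w=\psi u$ satisfies
\[
\Ll w-\mathcal Tw-e^{mr}\psi_tu\in H^{s+\alpha}(\R;\V'),\qquad\mathcal Tw=\sum_iD^iT_{\nabla F_i(U)}Jw .
\]
By Lemma \ref{linear} ii), $w-\Ll^{-1}\mathcal Tw\in H^{s+\alpha}(\R;\V)$. The operator $\Ll^{-1}\mathcal T$ has norm at most $C(s_0)\eps<1$ on both $H^s(\R;\V)$ and $H^{s+\alpha}(\R;\V)$. The Neumann series gives $w\in H^{s+\alpha}(\R;\V)$, and the claim follows by induction.

Finally, $\zeta(t)=X(t,\frac12)-\frac12-\int_0^{1/2}u\,dy$. The integral is a bounded functional on $\V$, because $m>a$. Hence $\zeta\in H^{s_0}$ near $t_0$. Since $t_0$ and $s_0$ were arbitrary, $\zeta\in C^\infty(t_1,t_2)$.
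\end{proof}

\end{document}
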